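\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\let\eps\varepsilon

\title{Exact Ramsey numbers of odd cycles via a second moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R_k(C_n)$ be the $k$-colour Ramsey number of the cycle on $n$ vertices. Jenssen and Skokan proved that
$$
R_k(C_n)=2^{k-1}(n-1)+1
$$
when $n$ is odd and large in terms of $k$, and that all nearly extremal colourings arise from perfect matchings of the hypercube. We give a short elementary proof of both results. One application of the Cauchy--Schwarz inequality replaces their nonlinear optimisation, and neither the regularity lemma nor compactness is needed. As a consequence, the formula holds for all odd $n\geq 2^{Ck}$, where $C$ is an absolute constant.
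\end{abstract}

\maketitle

\section{Introduction}

The \emph{$k$-colour Ramsey number} $R_k(G)$ of a graph $G$ is the smallest $N$ for which a monochromatic copy of $G$ appears whenever the edges of $K_N$ are coloured with $k$ colours. Few of these numbers are known exactly once $k\geq3$. For cycles, the case of two colours was settled in the 1970s by Bondy and Erd\H{o}s~\cite{BE}, Faudree and Schelp~\cite{FS} and Rosta~\cite{Ros}. The following extension to more colours is usually credited to Bondy and Erd\H{o}s.

\begin{conjecture}\label{conj}
For all $k\geq2$ and all odd $n>3$ we have $R_k(C_n)=2^{k-1}(n-1)+1$.
\end{conjecture}

The lower bound appears in work of Erd\H{o}s and Graham~\cite{ErdGra}. For $k=3$, \L uczak~\cite{Luc} proved the conjecture asymptotically, and Kohayakawa, Simonovits and Skokan~\cite{KSS} proved it exactly for large $n$. For general $k$, \L uczak, Simonovits and Skokan~\cite{LSS} obtained the upper bound $k2^kn+o(n)$. Jenssen and Skokan~\cite{JS} then proved the conjecture for every fixed $k$ and all sufficiently large odd $n$. Some condition on $n$ is needed, since Day and Johnson~\cite{DJ} disproved the formula for each fixed odd $n$ and large $k$. See~\cite{ACJMR,HYC,Ste} for recent progress in that range.

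The proof in~\cite{JS}, which is the only one we know of for general $k$, uses the regularity lemma to pass to an optimisation problem in $3^k$ variables. That problem is solved by compressions and the Karush--Kuhn--Tucker conditions. Compactness and a two-colour theorem on connected matchings then give an approximate structure, which is transferred back to the original colouring. No bound on $n$ in terms of $k$ results. The purpose of this paper is to give a direct proof, which also supplies such a bound.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $k\geq2$ and all odd $n\geq2^{Ck}$,
$$
R_k(C_n)=2^{k-1}(n-1)+1.
$$
\end{theorem}

We also prove the stability theorem of~\cite{JS}, in a quantitative form (Theorem~\ref{stab}). The only results we quote are two classical degree conditions, due to Dirac and to P\'osa.

In outline, we discard a few edges so that every monochromatic component either is bipartite in a strong sense or has no path on $n$ vertices. We choose a random side of each bipartite component and count, with suitable weights, the vertices that agree with all our choices. The variance of this count is non-negative, and this alone gives $R_k(C_n)\leq(2^{k-1}+o(1))n$. When the bound is nearly attained, the same inequality produces $2^{k-1}$ large monochromatic cliques. Every other vertex extends one of these cliques, which gives the exact result.

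Several of the ideas have earlier sources. Splitting each colour into a bipartite part and a sparse part goes back to~\cite{Luc,LSS}. From~\cite{JS} we take the hypercube colourings, the view of a vertex as a subcube whose dimension is its weight, and the idea of placing a leftover vertex by switching the sides of bipartite components. Choosing sides at random is the classical argument for the bound of Hansel~\cite{Han} and of Katona and Szemer\'edi~\cite{KS} on covering $K_N$ by bipartite graphs. The main new ingredient is the second moment estimate of Lemma~\ref{moment}.

\section{Notation and Terminology}

We write $[k]=\{1,\ldots,k\}$. The order, size and minimum degree of a graph $G$ are $v(G)$, $e(G)$ and $\delta(G)$. The subgraph induced by $X$ is $G[X]$, and $G-X$ is obtained by deleting those vertices of $G$ that lie in $X$. For disjoint $X$ and $Y$, the number of edges between them is $e(X,Y)$. The \emph{length} of a path or cycle is its number of edges. If the edges of $G$ are coloured with $[k]$, then $G_i$ is the spanning subgraph formed by the edges of colour $i$. An arc $u\to v$ has \emph{tail} $u$ and \emph{head} $v$.

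We write $f\lesssim g$ if $f\leq2^{ck}g$ for some absolute constant $c$. A reader content with fixed $k$ may read this as $f=O_k(g)$.

\section{Decomposition, Hypercube Colourings and Stability}\label{sec:statements}

In this section we state the decomposition that replaces the regularity lemma, recall the extremal colourings, and formulate the stability theorem.

\subsection{The Decomposition}
The following lemma is proved in Section~\ref{sec:decomp}.

\begin{lemma}\label{decomp}
There is an absolute constant $n_0$ such that the following holds for $n\geq n_0$. From any graph $G$ with no copy of $C_n$ one can delete at most $n^{-1/4}v(G)^2$ edges so that every component $H$ of the remaining graph satisfies at least one of the following:
\begin{enumerate}[(a)]
\item $H$ has no path on $n$ vertices;
\item $G[V(H)\cup\{v\}]$ is bipartite for every $v\in V(G)$.
\end{enumerate}
\end{lemma}

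We call a component \emph{short} if it satisfies (a), and \emph{long} otherwise. A long component is connected and bipartite, so it has two well-defined \emph{sides}. Condition (b) concerns the original graph $G$, including the deleted edges. It tells us that
\begin{equation}\label{sides}
\text{each side is independent in $G$, and no vertex of $G$ has neighbours in both sides.}
\end{equation}

\subsection{Hypercube Colourings}
We record an edge of the hypercube $Q_k$ as a word $\tau\in\{0,1,\ast\}^k$ with exactly one $\ast$, placed in the coordinate where its two ends differ. Two edges $\sigma,\tau$ are disjoint precisely when the set
$$
\Delta(\sigma,\tau)=\{j\in[k]:\{\sigma_j,\tau_j\}=\{0,1\}\}
$$
is non-empty. Given a perfect matching $\mathcal{M}$ of $Q_k$, take disjoint sets $V_\tau$ of size $m$, one for each $\tau\in\mathcal M$. Give all pairs inside $V_\tau$ the colour $i$ for which $\tau_i=\ast$, and give each pair between $V_\sigma$ and $V_\tau$ some colour from $\Delta(\sigma,\tau)$. Following~\cite{JS}, we call the result a \emph{hypercube colouring} with clique size $m$.

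Each monochromatic component of such a colouring is bipartite or has $m$ vertices. Taking $m=n-1$ shows that, for odd $n$,
\begin{equation}\label{lower}
R_k(C_n)\geq2^{k-1}(n-1)+1.
\end{equation}

\subsection{Stability}
We measure the distance between colourings as in~\cite{JS}.

\begin{definition}
A $k$-coloured graph $G$ is \emph{$\eps$-close} to a $k$-coloured graph $H$ if $V(H)\subseteq V(G)$ and $\abs{E(G_i)\triangle E(H_i)}\leq\eps v(G)^2$ for every $i\in[k]$.
\end{definition}

\begin{theorem}\label{stab}
There is an absolute constant $\lambda\geq1$ with the following property. Let $k\geq2$, let $n$ be odd, let $n^{-1/4}\leq\eta\leq2^{-\lambda k}$ and let $N\geq(2^{k-1}-\eta)n$. If $G$ is a $k$-coloured $K_N$ with no monochromatic $C_n$, then $N\leq2^{k-1}(n-1)$ and $G$ is $2^{\lambda k}\eta$-close to a hypercube colouring.
\end{theorem}

Given $0<\eps<1$, we may take any $\eta\leq2^{-\lambda k}\eps$ and any odd $n\geq\eta^{-4}$, and so we recover the stability theorem of~\cite{JS}. Theorem~\ref{main} follows with $C=4\lambda$. Indeed, if $n\geq2^{4\lambda k}$ is odd, then $\eta=n^{-1/4}$ and $N=2^{k-1}(n-1)+1$ satisfy the numerical hypotheses. Hence every $k$-colouring of $K_N$ has a monochromatic $C_n$, which matches~\eqref{lower}.

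\subsection{Overview of the Proof}
Apply Lemma~\ref{decomp} to every colour, and let $\omega(u)$ count the colours in which $u$ lies in a short component. In Section~\ref{sec:short} we orient the short components so that $u$ has outdegree at most $\omega(u)n/2$ in total. In Section~\ref{sec:moment} we show that, up to a small error, $2^{-k}N^2$ is at most twice the sum of $2^{-\omega(u)}$ over all arcs $u\to v$. Thus, up to that error,
$$
2^{-k}N^2\leq n\sum_u\omega(u)2^{-\omega(u)}\leq nN/2,
$$
that is, $N\leq2^{k-1}n$. Near equality forces almost all outdegrees to be nearly as large as possible, and from this we extract the cliques. Section~\ref{sec:main} deals with the vertices outside them.

\section{Proof of the Decomposition Lemma}\label{sec:decomp}

We first delete sparse cuts, a standard step used for instance by Conlon, Fox and Sudakov~\cite{CFS}. In a component that fails (b) we then build a small structure which would complete any path on $n$ vertices to a copy of $C_n$. Its main part is a path of adjustable length, in the spirit of the adjusters of Liu and Montgomery~\cite{LM}. For related results on cycle lengths in dense graphs, see~\cite{GHS,NS}.

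\begin{proof}[Proof of Lemma~\ref{decomp}]
Put $\alpha=n^{-1/4}$. While the vertex set of some component has a partition $X\cup Y$ with $e(X,Y)<\alpha\abs{X}\abs{Y}$, delete the edges between $X$ and $Y$. A pair of vertices is separated at most once, so we delete at most $\alpha v(G)^2/2$ edges in all. Afterwards, every partition of a component satisfies $e(X,Y)\geq\alpha\abs X\abs Y$.

Let $H$ be a component that satisfies neither (a) nor (b). Put
$$
h=v(H)\geq n,\qquad d=\alpha h/4,\qquad D=\lceil12/\alpha\rceil,
$$
and call a set \emph{small} if it has at most $d$ elements. It is enough to find a small set $Z^*$ such that $H-Z^*$ has no path on $n$ vertices. Indeed, deleting the at most $\alpha h^2/4$ edges of $H$ that meet $Z^*$ then breaks $H$ into components satisfying (a), and doing this for all such $H$ costs at most $\alpha v(G)^2/4$ edges.

All the sets that we remove from $H$ below have at most $3D^2\ln h$ elements. They are therefore small when $n_0$ is large, because $D^2/\alpha\leq169n^{3/4}$ and $h/\ln h\geq n/\ln n$.

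\medskip\noindent\emph{Step 1: if $Z$ is small, then $H-Z$ has minimum degree at least $d$ and diameter at most $D$.}
A set $X\subseteq V(H-Z)$ with $\abs X\leq h/2$ sends at least $\alpha\abs Xh/2-d\abs X=d\abs X$ edges to the rest of $H-Z$. So $H-Z$ is connected and has minimum degree at least $d$. Along a shortest path between two vertices, the neighbourhoods of every third vertex are pairwise disjoint. The length of such a path is therefore less than $3h/d\leq D$.

\medskip\noindent\emph{Step 2: a path of adjustable length.}
Choose $v$ such that $G[V(H)\cup\{v\}]$ is not bipartite. We may assume that this graph is connected, since otherwise any $v\in V(H)$ would serve. Its diameter is at most $D+1$, so breadth-first search finds in it an odd cycle $O$ of length $\ell\leq2D+3$. Let $xy$ be an edge of $O$ with $x,y\in V(H)$.

By Step 1 we can pick a set $Y$ of $\lfloor d/2\rfloor$ neighbours of $y$ in $H-V(O)$, and each vertex of $Y$ has at least $d/2$ neighbours in $H-V(O)$ outside $Y$. This gives a bipartite graph with at least $d^2/5$ edges and at most $h$ vertices. It has a subgraph of minimum degree at least $d^2/(5h)\geq\sqrt n/80\geq4D+3$. Hence $H-V(O)$ contains a path $z_0z_1\ldots z_{4D+2}$ with $z_{2j}\in Y$ for $0\leq j\leq2D+1$. Let $Z_0$ consist of the vertices of this path and of $O$.

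We may go from $x$ to $y$ in either direction around $O$, and then follow $yz_{2j}z_{2j-1}\ldots z_0$. These paths have lengths $2j+2$ and $2j+\ell$. Since $\ell$ is odd,
\begin{equation}\label{adjust}
\text{$G[Z_0]$ contains an $xz_0$-path of every length in $[2D+3,\,4D+3]$.}
\end{equation}

\medskip\noindent\emph{Step 3: connecting sets.}
Let $Z$ be small and let $r\in V(H-Z)$. By averaging, for each $U\subseteq V(H-Z)$ some vertex of $H-Z$ is adjacent to at least $\alpha\abs U/4$ vertices of $U$. Greedy choice therefore gives a dominating set of $H-Z$ of size at most $\lceil(4/\alpha)\ln h\rceil\leq D\ln h$. Join each of its vertices to $r$ by a shortest path in $H-Z$, and let $R(Z,r)$ be the set of all vertices on these paths. Then $\abs{R(Z,r)}\leq D^2\ln h+1$, and every other vertex of $H-Z$ is joined to $r$ by a path of length at most $D+1$ whose remaining vertices lie in $R(Z,r)$. Put
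$$
R_1=R(Z_0\setminus\{x\},\,x),\qquad R_2=R\big((Z_0\cup R_1)\setminus\{z_0\},\,z_0\big),\qquad Z^*=Z_0\cup R_1\cup R_2.
$$

\medskip\noindent\emph{Step 4: closing the cycle.}
Suppose that $H-Z^*$ has a path on $n$ vertices, and take a subpath of length $n-4D-5$. Join one of its ends to $x$ through $R_1$, and the other to $z_0$ through $R_2$. The total length $t$ of these two connections lies in $[2,2D+2]$. By~\eqref{adjust} there is an $xz_0$-path of length $4D+5-t$ in $G[Z_0]$. The four paths together form a copy of $C_n$, a contradiction.
\end{proof}

\section{Graphs Without Long Paths}\label{sec:short}

Here we prove two simple lemmas, one from each of the following classical results.

\begin{theorem}[Dirac~\cite{Dir}]\label{dirac}
A connected graph $H$ has a path on $\min\{v(H),2\delta(H)+1\}$ vertices.
\end{theorem}

\begin{theorem}[P\'osa~\cite{Pos}]\label{posa}
Let $H$ be a graph on $n\geq3$ vertices. If for every integer $1\leq r<n/2$ fewer than $r$ vertices have degree at most $r$, then $H$ is Hamiltonian.
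\end{theorem}

The first lemma is the usual proof of the Erd\H{o}s--Gallai theorem on paths~\cite{EG}, recorded as an orientation.

\begin{lemma}\label{orient}
Let $n$ be odd and let $F$ be a graph with no path on $n$ vertices. Then $V(F)$ can be partitioned into a sequence $u_1,\ldots,u_p$ of \emph{peeled} vertices and a family of sets called \emph{clusters}, and $F$ can be oriented, in such a way that:
\begin{enumerate}[(i)]
\item every outdegree is at most $n/2$;
\item each cluster $A$ satisfies $\abs A<n$ and $\delta(F[A])\geq n/2$, and every arc with tail in $A$ has its head in $A$;
\item every arc with tail $u_j$ has its head in $\{u_{j+1},\ldots,u_p\}$ or in a cluster.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as the current graph has a vertex of degree less than $n/2$, direct its remaining edges away from it and remove it. This defines $u_1,\ldots,u_p$. The clusters are the vertex sets of the components that are left. Each has minimum degree at least $n/2$, and hence has fewer than $n$ vertices by Theorem~\ref{dirac}. Orient each cluster by regarding it as a subgraph of a regular tournament on $n$ vertices.
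\end{proof}

The second lemma limits the edges that can leave a dense set of almost $n$ vertices.

\begin{lemma}\label{leave}
Let $G$ be a graph with no copy of $C_n$. Let $A$ be a set of $n-s$ vertices, where $s\geq1$, with $\delta(G[A])\geq n/2$. Then fewer than $s$ vertices outside $A$ have more than $s$ neighbours in $A$. In particular, at most $s\,v(G)$ edges have exactly one end in $A$.
\end{lemma}

\begin{proof}
Otherwise, add $s$ such vertices to $A$. In the resulting graph on $n$ vertices, every degree exceeds $s$ and at most $s$ degrees are below $n/2$. Theorem~\ref{posa} then gives a copy of $C_n$, a contradiction. It follows that at most $s\abs A+s(v(G)-\abs A)$ edges have exactly one end in $A$.
\end{proof}

\section{The Second Moment and the Large Cliques}\label{sec:moment}

From now on $k$, $n$, $\eta$, $N$ and $G$ are as in Theorem~\ref{stab}. We assume that $N\leq2^{k-1}n$. This loses nothing, because a larger $G$ would have an induced subgraph on $2^{k-1}n$ vertices contradicting the first conclusion of the theorem. The constants implicit in $\lesssim$ will not depend on $\lambda$. By taking $\lambda$ large we may therefore assume that $n\geq n_0$, and that each quantity below which is $\lesssim\sqrt\eta$ is less than $1/10$.

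Apply Lemma~\ref{decomp} to each $G_i$. Every edge of $G$ is then either \emph{discarded}, or \emph{short} or \emph{long} according to the component that contains it. The number of discarded edges is at most $k\eta N^2\lesssim\eta n^2$. Let $F_i$ be the union of the short components of colour $i$, including the one-vertex components, and orient it by Lemma~\ref{orient}. The \emph{weight} of a vertex $u$ is
$$
\omega(u)=\abs{\{i\in[k]:u\in V(F_i)\}}.
$$
Its total outdegree $d^+(u)$ in $F_1,\ldots,F_k$ is at most $\omega(u)n/2$.

Now choose one side of every long component of every colour, uniformly and independently. Let $B_u$ be the event that, in each of the $k-\omega(u)$ long components containing $u$, the side containing $u$ is chosen. Three facts are immediate:
\begin{enumerate}[(B1)]
\item $\PP(B_u)=2^{\omega(u)-k}$;
\item if $uv$ is a long edge, then $B_u\cap B_v=\emptyset$;
\item if $B_v\not\subseteq B_u$, then $\PP(B_u\mid B_v)\leq1/2$.
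\end{enumerate}
Let $g(u)$ be the number of arcs $u\to v$ with $B_v\subseteq B_u$, so that $g(u)\leq d^+(u)\leq\omega(u)n/2$. The next lemma says that these inequalities are nearly tight on average.

\begin{lemma}\label{moment}
The number of vertices of weight $0$ is $\lesssim\eta n$, and
\begin{equation}\label{key}
\sum_u\Big(\frac{\omega(u)n}{2}-g(u)\Big)\lesssim\eta n^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $X=\sum_u2^{-\omega(u)}\mathbf{1}_{B_u}$. By (B1) we have $\EE X=2^{-k}N$ and $\EE X^2=2^{-k}\sum_{u,v}\kappa(u,v)$, where the sum is over ordered pairs and
$$
\kappa(u,v)=2^{k-\omega(u)-\omega(v)}\,\PP(B_u\cap B_v)=2^{-\omega(u)}\,\PP(B_u\mid B_v).
$$
The first expression shows that $\kappa$ is symmetric, and the second that $\kappa\leq1$. From $(\EE X)^2\leq\EE X^2$ we obtain
$$
\sum_{u,v}\kappa(u,v)\geq2^{-k}N^2\geq\frac{nN}{2}-\eta n^2.
$$

We now bound the same sum from above. The diagonal terms and the discarded edges contribute a total $E\lesssim\eta n^2$. Long edges contribute nothing, by (B2). An arc $u\to v$ contributes $2\kappa(u,v)$. By (B3) this is at most $2\cdot2^{-\omega(u)}$ if $B_v\subseteq B_u$, and at most $2^{-\omega(u)}$ otherwise. Since $\omega2^{-\omega}\leq1/2$ for every integer $\omega\geq0$, it follows that
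$$
\sum_{u,v}\kappa(u,v)\leq E+\sum_u2^{-\omega(u)}\big(d^+(u)+g(u)\big)\leq E+\frac{nN}{4}+\sum_u2^{-\omega(u)}g(u).
$$
Comparing the two bounds gives
$$
\sum_u\Big(\frac n4-2^{-\omega(u)}g(u)\Big)\lesssim\eta n^2.
$$
The term corresponding to $u$ is at least $2^{-\omega(u)}(\omega(u)n/2-g(u))\geq0$, and it equals $n/4$ if $\omega(u)=0$. Both assertions follow.
\end{proof}

We next use~\eqref{key} to show that almost every vertex has weight exactly $1$. The reason is that each $F_i$ must consist essentially of almost complete clusters, and two such clusters of different colours can barely overlap.

\begin{lemma}\label{weight}
The number of vertices of weight at least $2$ is $\lesssim\sqrt\eta\,n$.
\end{lemma}

\begin{proof}
Fix a colour $i$. For $U\subseteq V(F_i)$, let $a(U)$ be the number of arcs of $F_i$ with tail in $U$. As $g(u)\leq d^+(u)$ and all outdegrees in all colours are at most $n/2$, inequality~\eqref{key} implies that
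\begin{equation}\label{deficit}
n\abs U/2-a(U)\lesssim\eta n^2\qquad\text{for all }U\subseteq V(F_i).
\end{equation}

Let $A$ be a cluster of $F_i$, and let $\mu(A)$ be the number of pairs in $A$ that are not edges of $F_i$. Then $a(A)=\binom{\abs A}{2}-\mu(A)$ and $\abs A>n/2$, so
$$
n\abs A/2-a(A)\geq(n-\abs A)n/4+\mu(A).
$$
By~\eqref{deficit} we have $n-\abs A\lesssim\eta n$ and $\mu(A)\lesssim\eta n^2$. There are at most $2N/n\leq2^k$ clusters in $F_i$. Applying Lemma~\ref{leave} to each of them in $G_i$, we see that the number of edges of $F_i$ between peeled vertices and clusters is $\lesssim\eta n^2$.

Let $L$ consist of the last $(n-1)/2$ peeled vertices of $F_i$, or of all of them if there are fewer. An arc with tail in $L$ ends in $L$ or in a cluster, and at most $\abs L^2/2\leq n\abs L/4$ arcs lie inside $L$. So~\eqref{deficit} gives $n\abs L/4\lesssim\eta n^2$, that is, $\abs L\lesssim\eta n$. In particular $\abs L<(n-1)/2$, so $L$ contains every peeled vertex of $F_i$.

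Finally, let $A$ and $A'$ be clusters of different colours. Every pair in $A\cap A'$ is counted by $\mu(A)$ or by $\mu(A')$, and hence $\abs{A\cap A'}\lesssim\sqrt\eta\,n$. A vertex of weight at least $2$ is peeled in some colour or lies in one of these intersections, of which there are at most $(k2^k)^2$. The lemma follows.
\end{proof}

Partition $V(G)$ into \emph{classes} by putting $u$ and $v$ together when $B_u=B_v$. Equivalently, $u$ and $v$ lie in the same long components, and on the same side of each. A class $A$ thus has a well-defined weight and a well-defined event $B_A$.

Suppose that $A$ has weight $1$, and let $c(A)$ be the unique colour $i$ with $A\subseteq V(F_i)$. In each of the other colours, $A$ is contained in one side of a long component. By~\eqref{sides}, the class $A$ is therefore a clique of colour $c(A)$, and in particular $\abs A<n$.

\begin{definition}
A \emph{core} is a class of weight $1$ with at least $2n/3$ vertices.
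\end{definition}

\begin{proposition}\label{cores}
The following hold.
\begin{enumerate}[(i)]
\item Every core $A$ satisfies $n-\abs A\lesssim\eta n$.
\item The number of edges between distinct cores that are not long is $\lesssim\eta n^2$. In particular, any two cores are joined by a long edge.
\item There are exactly $2^{k-1}$ cores, and their events $B_A$ partition the probability space.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A$ be a class of weight $1$, and let $u\to v$ be an arc with $u\in A$ and $B_v\subseteq B_u$. As $v$ is an end of a short edge, $\omega(v)\geq1$, and so $\PP(B_v)\geq\PP(B_u)$. Hence $B_v=B_u$, that is, $v\in A$. It follows that $\sum_{u\in A}g(u)\leq\abs A^2/2$. All terms in~\eqref{key} are non-negative, so
$$
\sum_{A}\abs A\,(n-\abs A)\lesssim\eta n^2,
$$
where the sum is over the classes of weight $1$. This proves (i). It also shows that the number of vertices of weight $1$ outside the cores is $\lesssim\eta n$.

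There are at most $3N/(2n)\leq2^k$ cores. A short edge leaving a core $A$ has colour $c(A)$, and by Lemma~\ref{leave} there are at most $(n-\abs A)N\lesssim\eta n^2$ such edges. Adding the discarded edges gives the first part of (ii). The second part holds because there are at least $4n^2/9$ edges between any two cores.

By Lemmas~\ref{moment} and~\ref{weight} and the first paragraph, the number of vertices outside the cores is $\lesssim\sqrt\eta\,n$. So the cores cover more than $(2^{k-1}-1)n$ vertices. Each has fewer than $n$ vertices, and hence there are at least $2^{k-1}$ of them. By (ii) and (B2) their events are pairwise disjoint, and by (B1) each has probability $2^{1-k}$. As the probability space is finite and uniform, (iii) follows.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

We now prove Theorem~\ref{stab}. As we saw in Section~\ref{sec:statements}, this also proves Theorem~\ref{main}.

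\begin{proof}[Proof of Theorem~\ref{stab}]
Let $v$ be any vertex of $G$. In each long component, of colour $j$ say, choose a side that contains no neighbour of $v$ in $G_j$. This is possible by~\eqref{sides}. By Proposition~\ref{cores}(iii), this choice of sides belongs to $B_A$ for some core $A$. For each $j\neq c(A)$, the set $A$ is then contained in a chosen side of colour $j$, so $v$ sends no edge of colour $j$ to $A$. Therefore either $v\in A$, or $v$ is joined to all of $A$ in the colour $c(A)$.

For a given core $A$ we have $\abs A>n-\abs A$. By Lemma~\ref{leave}, fewer than $n-\abs A$ vertices outside $A$ are joined to all of $A$ in the colour $c(A)$. So each of the $2^{k-1}$ cores accounts for at most $n-1$ vertices, and
$$
N\leq2^{k-1}(n-1).
$$

It remains to find a hypercube colouring close to $G$. Label the two sides of each long component $0$ and $1$ arbitrarily. To a core $A$ assign the edge $\tau(A)$ of $Q_k$ that has $\ast$ in coordinate $c(A)$ and, in every other coordinate $j$, the label of the side of colour $j$ containing $A$. If a long edge of colour $j$ joins cores $A$ and $A'$, then $j\in\Delta(\tau(A),\tau(A'))$. By Proposition~\ref{cores}(ii) and (iii), the $\tau(A)$ are therefore $2^{k-1}$ pairwise disjoint edges, and they form a perfect matching of $Q_k$.

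Let $m$ be the size of a smallest core. Keep $m$ vertices from each core and delete all other vertices of $G$. By Proposition~\ref{cores}(i), the number of deleted vertices is $N-2^{k-1}m\lesssim\eta n$. Whenever a remaining edge between distinct cores $A$ and $A'$ is not long, recolour it with a colour from $\Delta(\tau(A),\tau(A'))$. The result is a hypercube colouring with clique size $m$. By Proposition~\ref{cores}(ii), the total number of edges deleted or recoloured is $\lesssim\eta n^2$, and so it is at most $2^{\lambda k}\eta N^2$ when $\lambda$ is large.
\end{proof}

\noindent
\textbf{Concluding Remarks.} Let $n(k)$ be the least integer such that the formula of Conjecture~\ref{conj} holds for all odd $n\geq n(k)$. Theorem~\ref{main} gives $n(k)\leq2^{Ck}$, while the result of Day and Johnson~\cite{DJ} shows that $n(k)\to\infty$. We have not tried to optimise $C$. Our argument needs the number of discarded edges to be small compared with $n^2$ in a graph on about $2^{k-1}n$ vertices, so a subexponential bound on $n(k)$ would seem to require a further idea.

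\end{document}
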